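\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,a4wide}
\usepackage[leqno]{amsmath}
\usepackage[allcolors=blue,colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Nb}{\mathcal{N}}
\newcommand{\Sy}{\mathcal{S}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Failure of the strong comparison principle]{Failure of the strong comparison principle for $p$-Laplace equations with smooth coefficients}
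\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two different solutions $u\le v$ of a $p$-Laplace equation with smooth coefficients may coincide on an open set. For $n\ge5$ and every $p>2$ close to $2$ we show that this happens for the $p$-Laplacian of a smooth Riemannian metric which is arbitrarily close to the Euclidean one. It also happens for the $p(x)$-Laplacian with a smooth and almost constant exponent. Thus the strong minimum principle, and the Harnack inequalities which quantify it, have no counterpart for the difference of two solutions.
\end{abstract}

\maketitle

\section{Introduction}

By a classical theorem of Hopf, a nonnegative solution of a linear uniformly elliptic equation is either positive or identically zero. This is the strong minimum principle (SMP). By linearity it gives the strong comparison principle (SCP): two solutions $u\le v$ which touch at an interior point are equal. For nonlinear equations these are two different statements. We study them for the $p$-Laplace equation of a Riemannian metric $g$,
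\begin{equation}\label{metric}
\diver\Big(\sqrt{\det g}\;(g^{-1}Du\cdot Du)^{\frac{p-2}2}\,g^{-1}Du\Big)=0,
\end{equation}
and for the $p(x)$-Laplace equation
\begin{equation}\label{px}
\diver\big(|Du|^{p(x)-2}Du\big)=0 .
\end{equation}

SMP is well understood. For \eqref{metric} it follows from the Harnack inequality \cite{Tr}. For \eqref{px} with $p\in C^1$ it is due to Fan, Zhao and Zhang \cite{FZZ}, and Julin \cite{Ju} found its sharp quantitative form: if $u\ge0$ is a solution in $B_{2R}$, $R\le 1$, then
\begin{equation}\label{julin}
\int_{\inf_{B_R}u}^{\sup_{B_R}u}\frac{ds}{(R|\log s|+1)s}\le C .
\end{equation}

Much less is known about SCP, because the linear equation for $v-u$ degenerates at the common critical points of $u$ and $v$. For $p$-harmonic functions SCP holds when one of the gradients does not vanish \cite{To}, see also \cite{Da}, and it holds in the plane, where critical points are isolated \cite{Man}. There are further results for equations with a source term of strict sign, which forces the critical set to be small \cite{DS}, \cite{Le}. Without a source term and in dimensions $n\ge3$, SCP is a long-standing open problem of nonlinear potential theory, see \cite{HKM}, \cite{Li}.

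Our main result is that smoothness of the coefficients does not imply SCP. Throughout the paper $\Omega=(-1,1)^n$.

\begin{theorem}\label{main}
There is $\eps_0>0$ with the following property. If $n\ge5$ and $2<p<2+\eps_0$, there are a $C^\infty$ metric $g$ on $\R^n$ and continuous weak solutions $u,v$ of \eqref{metric} in $\Omega$ such that
\begin{equation}\label{touch}
u\le v\ \text{ in }\Omega,\qquad u=v\ \text{ in }\Omega\cap\{x_n\ge0\},\qquad u\not\equiv v .
\end{equation}
For any given $k$ the norm $\|g-I\|_{C^k(\R^n)}$ can be made arbitrarily small.
\end{theorem}

The same occurs in the Euclidean metric if the exponent is allowed to vary.

\begin{theorem}\label{mainpx}
There is $\eps_0>0$ with the following property. If $n\ge5$ and $2<p_0<2+\eps_0$, there are $p\in C^\infty(\R^n)$ and continuous weak solutions $u,v$ of \eqref{px} in $\Omega$ which satisfy \eqref{touch}. For any given $k$ the norm $\|p-p_0\|_{C^k(\R^n)}$ can be made arbitrarily small.
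\end{theorem}

In both cases there are balls $B_{2R}\subset\Omega$ with $\inf_{B_R}(v-u)=0<\sup_{B_R}(v-u)$. Hence no inequality of the type \eqref{julin}, with an integral which diverges at zero, holds for differences of solutions, even if the constant may depend on the solutions. In fact we prove more than \eqref{touch}: \emph{every} small change of the boundary values of $u$ on $\{x_n<-1/2\}$ leaves the solution unchanged in the upper half of the cube.

The restrictions on $n$ and $p$ come from the method. The theorems do not decide SCP for the Euclidean $p$-Laplacian with constant $p$.

The counterexample is built from solutions which are supported between two parallel hyperplanes. We call them \emph{sheets}. Points of $\R^n$ are written as $x=(x',z,t)$ with $z=x_{n-1}$ and $t=x_n$.

\begin{theorem}\label{sheet}
Let $n\ge5$ and $2<p<2+\eps_0$. There are $K\in(0,1)$ and positive constants $c,C,C_k$ such that for every large $T$ there exist a smooth metric $g_T$ and a solution $u_T\in C^1(\R^n)$ of \eqref{metric} for $g_T$ with the following properties.
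\begin{itemize}
\item[(i)] $\|g_T-I\|_{C^k(\R^n)}\le C_ke^{-cT}$ for every $k$, and $|u_T|+|Du_T|\le Ce^{Kz}$.
\item[(ii)] For $|t|\ge CT$ we have $g_T=I$ and $u_T=0$.
\item[(iii)] For $|t|\le1$ we have $g_T=I$ and $|Du_T|\ge ce^{Kz}$.
\end{itemize}
\end{theorem}

Sheets do not have the unique continuation property. We refer to \cite{Al} for that problem, to \cite{GK}, \cite{Me} for positive results in the plane and to \cite{Mar} for counterexamples with nonsmooth coefficients. A solution which vanishes on one side of a hyperplane would not be enough here. We need vanishing on both sides, with a metric so flat that infinitely many rescaled sheets can be stacked.

Here is the plan of the paper. Section 2 contains preliminary facts. In Section 3 we deduce Theorem \ref{main} from Theorem \ref{sheet}, and this short argument explains why SCP fails. Since $p>2$, a small perturbation of $u$ sees each sheet as a grounded conductor and each gap between sheets as an insulator. Its size drops from $M$ to about $M^{p/2}$ at every sheet. In Section 4 we show that orbits of a finite dimensional system give exact $p$-harmonic functions when $p$ is close to $2$. In particular we find a Euclidean $p$-harmonic function which decays exponentially on both sides of a hyperplane. It forms the middle of a sheet. In Section 5 we find a chain of orbits which returns to its starting point with a higher frequency, and by repeating the chain we reach zero in finite distance. Section 6 contains the proof of Theorem \ref{mainpx}.

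Several tools are borrowed. Patching together solutions of increasing frequency in thinner and thinner layers is the scheme of Pli\'s \cite{Pl} and Miller \cite{Mi}. There the frequency is raised by rough coefficients, while here it is raised by the nonlinearity. Periodic $p$-harmonic functions with exponential decay were used by Wolff \cite{Wo}, and separable solutions are obtained by perturbation from $p=2$ in \cite{ACP}. Treating an elliptic equation in a cylinder as a dynamical system goes back to Kirchg\"assner \cite{Ki}. The weighted variational argument in Section 6 follows Corvino \cite{Co}.

\section{Preliminaries}

We write both \eqref{metric} and \eqref{px} as $\diver\A(x,Du)=0$. The coefficients are always smooth, and boundary values are taken in the Sobolev sense. The field $\A$ is strictly monotone, the Dirichlet problem in $\Omega$ with Lipschitz data has a unique solution, this solution is continuous, and the weak comparison principle holds. A $C^1$ function which is a weak solution on both sides of a hyperplane is a weak solution across it.

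We denote $\eps=p-2\in(0,1)$. The term \emph{$p$-harmonic} refers to the Euclidean metric. Away from critical points it means that
\begin{equation}\label{nondiv}
\Delta u+\eps\Delta_\infty u=0,\qquad \Delta_\infty u=Du\cdot D\log|Du| .
\end{equation}
Since $p>2$, a function $u\in C^1\cap W^{2,1}_{loc}$ which satisfies \eqref{nondiv} a.e.\ on $\{Du\ne0\}$ is $p$-harmonic, by the chain rule.

Small errors in the equation will be absorbed in the metric as follows.

\begin{lemma}\label{absorb}
Let $n=5$ and $K>0$. Let $u=e^{Kz}v(x',t)$ be smooth and without critical points in a slab $\{t_1<t<t_2\}$, and set
\[
e=\frac{Du}{|Du|},\qquad \xi=-\frac{\diver(|Du|^{p-2}Du)}{(p-1)K|Du|^{p-1}}\,e_z .
\]
If $|\xi|\le1/10$, then $u$ solves \eqref{metric} for a metric $g=\mathcal G(e,\xi)$, where $\mathcal G$ is a fixed smooth function with $\mathcal G(e,0)=I$. This metric does not depend on $z$.
\end{lemma}

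\begin{proof}
The function $\diver(|Du|^{p-2}Du)$ depends on $z$ through the factor $e^{(p-1)Kz}$. Hence $J=|Du|^{p-1}(e+\xi)$ is divergence free. The matrix $M=I+\xi\otimes e+e\otimes\xi-(\xi\cdot e)e\otimes e$ is positive definite and $Me=e+\xi$. For $g^{-1}=aM$ the vector field in \eqref{metric} equals
\[
a^{\frac{p-5}2}(\det M)^{-\frac12}(1+\xi\cdot e)^{\frac{p-2}2}J ,
\]
and we choose $a$ so that the factor in front of $J$ is one.
\end{proof}

\section{Shielding by thin sheets}

Denote $t_j=-1/j$, $N_j=j^4$, $\Theta_j=e^{\sqrt j}$ and $S_j=\Omega\cap\{|t-t_j|<1/N_j\}$. The next result applies to both equations.

\begin{proposition}\label{shield}
Let $2<p<3$ be a constant, let $j_0\ge3$ and let $u\in C^1(\overline\Omega)$ solve $\diver\A(x,Du)=0$. Assume that for every $j\ge j_0$
\begin{itemize}
\item[(a)] in $S_j$ we have $\A(x,\xi)=|\xi|^{p-2}\xi$ and $e^{-3\Theta_j}\le|Du|\le1$,
\item[(b)] between $S_{j-1}$ and $S_j$ there is a slab $S_j'$ of width $1/N_j$ in which $\A(x,\xi)=|\xi|^{p-2}\xi$ and $u=0$.
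\end{itemize}
Then there is $c_0\in(0,1)$ such that the following holds. If $\chi$ is Lipschitz, $|\chi|\le c_0$ and $\chi=0$ for $t\ge-1/2$, then the solution $v$ with boundary values $u+\chi$ equals $u$ in $\Omega\cap\{t\ge0\}$.
\end{proposition}

\begin{proof}
We treat $w=(v-u)_+$, the argument for $(u-v)_+$ being the same. Let $M_j=\sup_{\{t>t_j\}}w$. By comparison $M_j\le c_0$. The field $J=\A(x,Dv)-\A(x,Du)$ is divergence free and $J\cdot Dw\ge0$. At the points of $S_j\cup S_j'$ where $w>0$ we have
\begin{equation}\label{mono}
J\cdot Dw\ge c(|Du|+|Dw|)^{p-2}|Dw|^2,\qquad |J|\le C(|Du|+|Dw|)^{p-2}|Dw| .
\end{equation}

Let $\zeta(t)$ increase linearly from $0$ to $1$ across $S_j'$ and be constant on both sides. Testing with $\zeta^pw$ and using $u=0$ in $S_j'$ gives
\[
\int_\Omega\zeta^pJ\cdot Dw\le pN_jM_{j-1}\int_{S_j'}\zeta^{p-1}|Dw|^{p-1}.
\]
In $S_j'$ we have $J\cdot Dw=|Dw|^p$, so by Young's inequality the left side is at most $CN_j^pM_{j-1}^p$. In $S_j$ the integrand is at least $ce^{-3\Theta_j}|Dw|^2$. Since $w$ vanishes on the lateral boundary of $S_j$, the Poincar\'e inequality yields
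\begin{equation}\label{L2}
\|w\|_{L^2(S_j)}\le e^{C\Theta_j}M_{j-1}^{p/2}.
\end{equation}

Next let $0\le\zeta(t)\le1$ be a cut-off function in $S_j$ with $\|\zeta'\|_\infty\ge1$, and test with $\zeta^p(w-k)_+$ for $k\ge0$. By \eqref{mono}, Young's inequality and the bounds $w\le1$, $|Du|\le1$,
\[
\int\big|D\big(\zeta^{p/2}(w-k)_+\big)\big|^2\le Ce^{3\Theta_j}\|\zeta'\|_\infty^p\int_{\{\zeta>0\}}(w-k)_+^2 .
\]
We use De Giorgi's iteration. Let $Y_i$ be the integral of $(w-k+2^{-i}k)_+^2$ over $\Omega\cap\{2N_j|t-t_j|<1+2^{-i}\}$. The previous inequality and the Sobolev inequality give $Y_{i+1}\le e^{C\Theta_j}C^ik^{-4/n}Y_i^{1+2/n}$. Thus $Y_i\to0$ for $k=e^{C'\Theta_j}\|w\|_{L^2(S_j)}$, that is, $w\le k$ in the middle half of $S_j$. By comparison $w\le k$ for all $t>t_j$. Together with \eqref{L2} this gives
\[
M_j\le e^{C\Theta_j}M_{j-1}^{p/2},\qquad\text{and so}\qquad
\Big(\frac2p\Big)^j\log M_j\le\Big(\frac2p\Big)^{j_0-1}\log c_0+C\sum_{i\ge j_0}\Big(\frac2p\Big)^i\Theta_i .
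\]
The series converges because $p>2$. For small $c_0$ the right side is negative and $M_j\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorem \ref{sheet}]
Let $u_j,g_j$ be given by Theorem \ref{sheet} with $T=j$, and define
\begin{equation}\label{stack}
u(x)=\sum_{j\ge j_0}e^{-2\Theta_j}u_j\big(N_j(x-t_je_n)\big),\qquad
g(x)=I+\sum_{j\ge j_0}(g_j-I)\big(N_j(x-t_je_n)\big).
\end{equation}
The $j$th terms vanish unless $|t-t_j|\le Cj^{-3}$, so for large $j_0$ their supports are separated by gaps of width at least $j^{-2}/2$. The $j$th term of $g$ has $C^k$ norm at most $C_kj^{4k}e^{-cj}$. Hence $g$ is smooth, and $\|g-I\|_{C^k}\to0$ as $j_0\to\infty$. The $j$th term of $u$ has $C^1(\overline\Omega)$ norm at most $CN_je^{N_j-2\Theta_j}$, which tends to zero. Hence $u\in C^1(\overline\Omega)$ and $u$ solves \eqref{metric}. In $S_j$ we have $|Du|\ge cN_je^{-N_j-2\Theta_j}\ge e^{-3\Theta_j}$. We apply Proposition \ref{shield} with $\chi=c_0(-t-1/2)_+$. Then $v\ge u$ by comparison, and $v\not\equiv u$ because the boundary values differ.
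\end{proof}

\section{Solutions which are almost harmonic}

Additional variables play no role in Theorem \ref{sheet}, so from now on $n=5$ and $x'\in\R^3$. The number $\eps$ is always the last parameter to be fixed.

A \emph{frame} consists of a torus $\T$ of dimension at most three with coordinates $\theta_i$, of positive definite matrices $G_\eps$ which depend smoothly on $\eps\ge0$, and of a symmetry class $\Sy$. Functions on $\T$ are regarded as functions of $x'$ through $\theta_i=k_i\cdot x'$, where the $k_i$ are any vectors with Gram matrix $G_\eps$. We write $D'$ and $\Delta_\eps$ for the resulting gradient and Laplacian, and $\av\cdot$ for the mean over $\T$. The class $\Sy$ consists of the even functions which change sign under a given translation of $\T$. Sometimes we also require invariance under further linear maps which preserve every $G_\eps$. All these symmetries are respected by \eqref{nondiv}.

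Let $\E$ be the kernel of $1+\Delta_0$ in $\Sy$ and let $\Pi$ be the orthogonal projection onto $\E$. In our frames $\E$ has an orthogonal basis $\vphi_j$ with $-\Delta_\eps\vphi_j=(1+\eps\delta_j+O(\eps^2))\vphi_j$. For $f=\sum a_j\vphi_j\ne0$ we define, using $G_0$,
\[
Q_f=f^2+|D'f|^2,\qquad V(f)=\sum V_j\vphi_j=\Pi\,\frac{D'f\cdot D'Q_f}{2Q_f},\qquad B(f)=\sum(V_j-\delta_ja_j)\vphi_j .
\]
The quotient is bounded, so $V$ is continuous, and $V$ is smooth near any $f$ with $Q_f>0$. The system $\dot f=B(f)$ is homogeneous, and we consider it modulo positive factors. To this end we fix a linear functional $\ell$ on $\E$ and an affine parametrization $b\mapsto f_b$ of $\{\ell=1\}$. The \emph{reduced field} $W(b)$ is the vector $B(f_b)-\ell(B(f_b))f_b$ written in the coordinates $b$.

A frame is \emph{standard} if $\T=(\R/2\pi\Z)^d$, the translation is $(\pi,\dots,\pi)$, the matrix $G_0$ has unit diagonal, and its nonzero entries above the diagonal together with $1$ are rationally independent. Then $\vphi_j=\cos\theta_j$ is a basis of $\E$. The means which define the $V_j$ in this case make sense for any $d$ and any positive semidefinite matrix $G$ with unit diagonal, and they are continuous in $(a,G)$. The next lemma is proved in Appendix \ref{app}.

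\begin{lemma}\label{taylor}
{\rm(a)} Let $f=\cos\theta_0+\sum_{j\ge1}a_j\cos\theta_j$ with independent $\theta_j$, and let $d_j=1-G_{0j}^2$. Then $V_0=\frac14\sum d_la_l^2+O(|a|^4)$ and, for $j\ge1$,
\[
\frac{V_j}{a_j}=\frac{d_j}2-\frac38d_j^2a_j^2-\sum_{l\ne0,j}\Big(\frac14d_jd_l+\frac12(G_{jl}-G_{0j}G_{0l})^2\Big)a_l^2+O(|a|^4).
\]
If there are three variables with $G_{01}=1$, $G_{02}=G_{12}=0$, then the remainders vanish for $a_2=0$.

{\rm(b)} Let $\theta_0=-\theta_1-\theta_2-\theta_3$, let $G_{ij}=-1/3$ for $i\ne j$ and let $f=\cos\theta_0+b\sum_{j=1}^3\cos\theta_j$. Then $V_0=\frac23b^2+O(b^3)$, and the coefficient of each $\cos\theta_j$, $j\geq 1$, in $V(f)$ is $\frac49b+\frac29b^2+O(b^3)$.
\end{lemma}

We look for $p$-harmonic functions of the form
\[
u=\exp\Big(Kz-\int_0^t\lambda\Big)\,v(\theta,t),\qquad v=f_{b(t)}+w\in\Sy,\qquad\Pi w=0 .
\]
Define the number $\lambda_0>0$ and the function $\nu(t)$ by
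\begin{equation}\label{riccati}
\lambda_0^2=1-\eps-K^2,\qquad\lambda^2-\lambda'=\lambda_0^2+\eps\nu .
\end{equation}
Then \eqref{nondiv} reads $v_{tt}-2\lambda v_t+(1+\Delta_0)v+\eps(\nu v+H)=0$, where
\begin{equation}\label{H}
\begin{split}
H&=(K^2+\lambda^2-1)v-\lambda v_t+\frac{\Delta_\eps-\Delta_0}{\eps}v+\frac{(v_t-\lambda v)Q_t+D'v\cdot D'Q}{2Q},\\
Q&=K^2v^2+(v_t-\lambda v)^2+|D'v|^2 .
\end{split}
\end{equation}
Let $Y$ be the vector $\Pi H-\ell(\Pi H)f_b$ in the coordinates $b$. After projection the equation becomes
\begin{equation}\label{system}
\begin{gathered}
\nu=-\ell(\Pi H),\qquad b''-2\lambda b'=-\eps Y,\\
\mathcal L_\lambda w:=w_{tt}-2\lambda w_t+(1+\Delta_0)w=-\eps\big((1-\Pi)H+\nu w\big).
\end{gathered}
\end{equation}
We use the norm $\|h\|=\sup_t\|h\|_{L^5(\T\times(t,t+1))}$, where $\T$ has measure one, and the corresponding $W^{2,5}$ norm $\|h\|_2$. The latter controls the $C^1$ norm.

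Consider first solutions for which $v$ and $\lambda$ do not depend on $t$. Then $K$ and $\lambda$ enter only through $\Lambda^2=K^2+\lambda^2=1-\eps+\eps\nu$. For $\eps=0$ the equation reduces to $w=0$ and $B(f_b)+\nu f_b=0$. Let $b_0$ be a nondegenerate zero of $W$ with $Q_{f_{b_0}}>0$. By the implicit function theorem in $C^{2,1/2}(\T)$ there is for small $\eps$ a locally unique solution $(F,\nu_*)$, and $F\to f_{b_0}$ in $C^\infty$ as $\eps\to0$. For $0\le K<\Lambda$ we call the $p$-harmonic function
\[
U=e^{Kz-\lambda_*t}F,\qquad\lambda_*=\sqrt{\Lambda^2-K^2},
\]
the \emph{wave} of $b_0$. Waves are considered up to positive factors and orthogonal maps of $x'$. Local uniqueness has two consequences. If $f_{b_0}$ belongs to a smaller frame, with fewer variables, shorter periods or more symmetries, then both frames give the same wave. And multiplying $G_\eps$ by $1+\eps\delta$ only multiplies $\Lambda$ and all the frequencies by $\sqrt{1+\eps\delta}$. The standard frame with $d=1$ and $G_\eps=1$ gives the \emph{plane wave}, for which $\nu_*=O(\eps)$.

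We say that $u$ \emph{tends to} $U$ as $t\to\infty$, or as $t\to-\infty$, if for some $a,\kappa>0$ and every $k$
\begin{equation}\label{tends}
|D^k(u-aU)|\le C_ke^{Kz-\lambda_*t}e^{-\kappa|t|}
\end{equation}
at that end. Since $U$ has no critical points, by elliptic regularity it is enough to check this for $k\le1$.

Our first solution is trapped near the hyperplane $t=0$. For $p=2$ there is no such solution, as one sees by separating variables.

\begin{proposition}\label{trapped}
There is $\sigma>0$ such that for every small $\eps>0$ there exist $K\in(0,1)$ with $\lambda_0^2\ge\sigma^2\eps$ and a smooth $p$-harmonic function $u=e^{Kz}\tilde u(x',t)$ without critical points, periodic in $x'$ and even in $t$, which tends to the plane wave as $t\to\infty$.
\end{proposition}

\begin{proof}
Let $r>0$ be small and $\delta=\frac49+r^2$. On $(\R/2\pi\Z)^3$ let $G_\eps$ have diagonal entries $1+\eps\delta$ and all other entries $-\frac13-\frac{\eps\delta}2$. Then $\theta_0=-\theta_1-\theta_2-\theta_3$ has frequency exactly one. We use the translation $(\pi,\pi,\pi)$ and require invariance under permutations. For $\eps=0$ we may take $\sqrt3k_j=(1,-1,-1)$, $(-1,1,-1)$, $(-1,-1,1)$. If $k$ is a frequency in $\Sy$, all coordinates of $\sqrt3k$ are odd integers. Hence $\E$ is spanned by $\cos\theta_0$ and $\sum_{j\ge1}\cos\theta_j$, and $1+\Delta_0\le-8/3$ on its orthogonal complement. For $f_b=\cos\theta_0+b\sum_{j\geq 1}\cos\theta_j$, Lemma \ref{taylor}(b) gives
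\[
\ell(B(f_b))=\tfrac23b^2+O(b^3),\qquad W(b)=-r^2b+\tfrac29b^2+O(b^3).
\]
The wave of $b=0$ is the plane wave $F=\cos\theta_0+w_*$. We substitute
\[
s=r\sqrt\eps\,t,\quad b=r^2y(s),\quad\lambda=r^3\sqrt\eps\,\mu(s),\quad w=w_*+\sqrt\eps\,\tilde w,\quad K^2=\Lambda^2-\lambda(\infty)^2 .
\]
Here $y,\tilde w$ are even in $t$ and $\mu$ is odd. We measure $y,\dot y,\ddot y,\dot\mu$ in $\|\cdot\|$ and $\tilde w$ in $\|\cdot\|_2$, all with the weight $e^{|s|/2}$. Now \eqref{riccati} says $\lambda'=\lambda^2-\lambda(\infty)^2-\eps(\nu-\nu_*)$, and \eqref{system} takes the form
\begin{equation}\label{soliton}
\ddot y-y+\tfrac29y^2=R_1,\qquad\dot\mu-\tfrac23y^2=R_2,\qquad(\partial_t^2+1+\Delta_0)\tilde w=R_3 .
\end{equation}
On bounded sets the $R_i$ and their Lipschitz constants are $O(r^2)+o(1)$ in the weighted norm, as $\eps\to0$ with $r$ fixed. Indeed, $Q$ is close to one, so $H$ is a smooth function of its arguments, and for $\eps=0$ we have $\Pi H=B(f_b)$. Moreover $\lambda$ occurs in \eqref{H} only through $K^2+\lambda^2$ or multiplied by a $t$-derivative. Hence $H$ agrees with its value on the plane wave when $y,\tilde w$, their derivatives, $\dot\mu$ and $\mu^2-\mu(\infty)^2$ vanish, and all these quantities are controlled with the weight.

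For $R_i=0$ the system \eqref{soliton} has the solution
\[
y_0=\tfrac{27}4\cosh^{-2}(s/2),\qquad\mu_0=\tfrac23\int_0^sy_0^2,\qquad\tilde w=0 .
\]
The linearization at this solution is triangular and has an inverse which is bounded independently of $r$ and $\eps$. For the first equation this holds because the decaying solutions of $\ddot y-y+\frac49y_0y=0$ are the multiples of the odd function $\dot y_0$. For the third it follows from $1+\Delta_0\le-8/3$. We fix $r$ small. For small $\eps$ the contraction principle gives a solution with $\mu(\infty)\ge\mu_0(\infty)/2>0$. Both $v-F$ and $\lambda-\lambda(\infty)$ decay exponentially, which gives \eqref{tends}. Finally $\lambda_0^2=\eps r^6\mu(\infty)^2-\eps\nu_*$ and $\nu_*=O(\eps)$.
\end{proof}

Next we construct solutions which lead from one wave to another. They may have critical points, so we cannot rely on smoothness of the reduced field.

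\begin{definition}
A \emph{model} is a continuous vector field $W_0$ in an open set $O\subset\R^m$ with two zeros $b_\pm$, near which it is $C^1$, such that the following holds. The matrix $DW_0(b_-)$ has no eigenvalue on the imaginary axis, and the eigenvalues of $DW_0(b_+)$ have negative real parts. There is a solution $b^0$ of $\dot b=W_0(b)$ with $b^0(-\infty)=b_-$, and every solution which agrees with $b^0$ near $-\infty$ exists for all times and converges to $b_+$.
\end{definition}

\begin{proposition}\label{link}
For every model there are arbitrarily small closed balls $\Nb_\pm$ centered at $b_\pm$, a compact set $\Nb\subset O$ containing them, and $\eta>0$ with the following property. Let $\rho,\sigma>0$ and assume that in some frame
\begin{itemize}
\item[(a)] $Q_{f_b}>0$ for $b\in\Nb_\pm$, and $\rho^{-1}W-W_0$ has norm at most $\eta$ in $C(\Nb)$ and in $C^1(\Nb_\pm)$,
\item[(b)] $\rho+|\ell(B(f_b))|\le\eta\sigma^2$ for $b\in\Nb$.
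\end{itemize}
Then $W$ has exactly one zero in each of $\Nb_\pm$, and it is nondegenerate. Let $U_\pm$ be the waves of these zeros. For every small $\eps>0$ and every $K\ge0$ with $\lambda_0^2\ge\sigma^2\eps$ there is a $p$-harmonic function $u=\exp(Kz-\int_0^t\lambda)v$, with $\lambda\ge\lambda_0/2$ and $\|v\|_2\le C$, which tends to $U_\pm$ as $t\to\pm\infty$. For fixed $\eps$ all the constants, including $a^{\pm1}$, $\kappa$ and $C_k$ in \eqref{tends}, are uniform in $K$.
\end{proposition}

\begin{proof}
Below $C_0$ denotes absolute constants, $C_1$ depends only on the model, and $C$ may also depend on the frame and on $\rho,\sigma$.

\emph{Step 1: the model.} Choose $\Nb_\pm$ so small that $|DW_0-DW_0(b_\pm)|\le\eta_2$ there, where $\eta_2$ depends only on $DW_0(b_\pm)$ and is fixed in Step 4. Shift the time $\tau$ so that $b^0(\tau)$ stays in the interior of $\Nb_-$ for $\tau\le0$. If $\eta_1$ is small and $|e(\tau)|\le2\eta_1$, then $\dot b=W_0(b)+e$ has on $(-\infty,0]$ a unique solution near $b^0$ with the same unstable component at $\tau=0$. There are $\tau_+$ and a compact set $\Nb$ such that, for small $\eta_1$, every continuation of it stays in $\Nb$ and lies in $\Nb_+$ for $\tau\ge\tau_+$. This follows from the Arzel\`a--Ascoli theorem, the definition of a model and the stability of $b_+$. Fix a $C^1$ field $\widetilde W$ with $|\widetilde W-W_0|\le\eta_1/4$ which equals $W_0$ on $\Nb_\pm$. For $|e|\le\eta_1$ we obtain in this way a unique solution $b=b[e]$ of
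\begin{equation}\label{forced}
\dot b=\widetilde W(b)+e ,
\end{equation}
and it depends continuously on $e$ under locally uniform convergence. The two time variables are related by $\tau=\omega t$, where $\omega=\rho\eps/(2\lambda_0)$. By (b) we have $\omega\le\eta\lambda_0$, and also $\omega\le C\sqrt\eps$.

\emph{Step 2: linear estimates.} Let $\|\nu\|\le2\eta\sigma^2$. The equation
\[
\lambda(t)-\lambda_0=\int_t^\infty e^{-2\lambda_0(s-t)}\big(\eps\nu-(\lambda-\lambda_0)^2\big)\,ds
\]
is solved by contraction. It gives a solution of \eqref{riccati} with
\[
|\lambda-\lambda_0|\le C_0\eps\|\nu\|/\lambda_0\le C_0\eta\min\{\lambda_0,\sigma\sqrt\eps\},\qquad\|\lambda'\|\le C\eps .
\]
Define $\M h(t)=2\lambda_0\int_t^\infty\exp(-2\int_t^s\lambda)h(s)\,ds$. This is an average over a $\tau$-interval of length about $\omega/\lambda_0\le\eta$, with total mass $1+O(\eta)$. Therefore
\begin{equation}\label{average}
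\|\M h\|_\infty\le\min\{C_0\|h\|,2\|h\|_\infty\},\qquad\|\M h-h\|_\infty\le C_0\eta\big(\|h\|_\infty+\|\dot h\|_\infty\big).
\end{equation}
When $b'$ is bounded, the equation for $b$ in \eqref{system} is equivalent to $\dot b=\M(Y/\rho)$.

On the orthogonal complement of $\E$ the operator $\mathcal L_\lambda$ is invertible and
\begin{equation}\label{inverse}
\|w\|_2\le C\lambda_0^{-1}\|\mathcal L_\lambda w\| .
\end{equation}
On the frequencies $|k|>1$ the symbol of $\mathcal L_{\lambda_0}$ has real part at most $-c$, so the inverse is bounded and $\lambda-\lambda_0$ is a small perturbation. Each of the finitely many frequencies $|k|<1$ gives an equation $y''-2\lambda y'+a^2y=h$ with $a>0$. If $h=0$ and $c$ is small, then $I=y'^2+a^2y^2-2c\lambda_0yy'$ is comparable to $y'^2+y^2$ and satisfies $I'\ge c'\lambda_0I$. Integration from $+\infty$ now gives \eqref{inverse}.

\emph{Step 3: existence.} We first replace the denominator $2Q$ in \eqref{H} by $2Q+\varsigma$, where $0<\varsigma\le\eps$. Let $\mathcal K$ be the set of triples $(e,w,\nu)$ with $w\in\Sy$, $\Pi w=0$ and
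\[
\|e\|_\infty\le\eta_1,\qquad\|e'\|\le M,\qquad\|w\|_2\le\eps^{1/4},\qquad\|\nu\|\le2\eta\sigma^2 .
\]
A triple determines $b=b[e]$, $\lambda$, $v$, $H$ and $Y$. We map it to
\[
\tilde e=\M(Y/\rho)-\widetilde W(b),\qquad\tilde w=-\eps\mathcal L_\lambda^{-1}\big((1-\Pi)H+\nu w\big),\qquad\tilde\nu=-\ell(\Pi H).
\]
By \eqref{forced} we have $\|b'\|+\|b''\|\le C\sqrt\eps$. Hence on each interval $(t_0,t_0+1)$ the function $v$ is $o(1)$-close to $f_{b(t_0)}$ in $W^{2,5}$. Also $K^2+\lambda^2=1+O(\eps)$. The last term of \eqref{H} is a linear combination of $\lambda'v$ and of the first and second derivatives of $v$. Its coefficients are bounded, and continuous where $Q>0$. Since the zero set of $Q_{f_b}$ has measure zero, dominated convergence and compactness of $\Nb$ give
\[
\|H\|\le C,\qquad\|\Pi H-B(f_b)\|=o(1)\quad\text{as }\eps\to0,
\]
uniformly on $\mathcal K$ and in $K$ and $\varsigma$. By (a), (b), \eqref{average} and \eqref{inverse},
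\[
\|\tilde e\|_\infty\le\tfrac12\eta_1+C_1\eta+o(1),\quad\|\tilde e'\|\le C_1,\quad\|\tilde w\|_2\le C\sqrt\eps,\quad\|\tilde\nu\|\le\eta\sigma^2+o(1).
\]
We take $M=C_1$ and $\eta$ small. Then $\mathcal K$ is mapped into itself for small $\eps$.

The set $\mathcal K$ is convex, and it is compact for weak convergence on bounded intervals. Under this convergence $\lambda,v,Dv$ converge locally uniformly, and $H$ is affine in $D^2v$ and $\lambda'$. Thus the map is continuous, and the Schauder--Tychonoff theorem gives a fixed point. Letting $\varsigma\to0$ along a subsequence we obtain a solution of \eqref{system}, with a function $H$ which satisfies $\|H\|\le C$ and is given by \eqref{H} wherever $Q>0$. By Section 2 the function $u$ is $p$-harmonic.

\emph{Step 4: the ends.} For small $\eta$ the claim about the zeros of $W$ follows from (a). We treat $t\to\infty$, the other end being the same. Let $(b_*,w_*,\nu_*,\lambda_*)$ correspond to $U_+$. For $t\ge t_+=\tau_+/\omega$ we have $b\in\Nb_+$ and $Q\ge c$, so there $H$ is a smooth function of its arguments. Fix $t_1>t_+$ and insert the weight $e^{-\kappa|t-t_1|}$ in all norms, where $\kappa$ is a small multiple of $\rho\eps$. The estimates of Step 2 remain valid. We write $\lesssim$ for an inequality which holds up to an additive term $C(\eps)e^{-\kappa(t_1-t_+)}$. Such a term accounts for the region $t<t_+$.

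Let $D_0=\|b-b_*\|_\infty$, $D_1=\|b'\|+\|b''\|+\|w-w_*\|_2$ and $D_2=\|\nu-\nu_*\|$. These are finite. The integral equation for $\lambda$ bounds $\lambda-\lambda_*$ and $\lambda'$ by $C\sqrt\eps D_2$. Subtracting the equations \eqref{system} of the two solutions we get
\[
D_2\lesssim C(D_0+D_1+\sqrt\eps D_2),\qquad D_1\lesssim C\sqrt\eps(D_0+D_1+D_2).
\]
Hence $D_2\lesssim CD_0$ and $D_1\lesssim C\sqrt\eps D_0$. Since $Y=0$ for the wave, it follows that $\|Y-W(b)+W(b_*)\|\lesssim o(1)D_0$. Let $A=DW_0(b_+)$. From $\dot b=\M(Y/\rho)$, (a) and \eqref{average} we obtain first $\|\dot b\|_\infty\lesssim C_1D_0$ and then
\[
\|\dot b-A(b-b_*)\|_\infty\lesssim\big(C_0\eta_2+C_1\eta+o(1)\big)D_0 .
\]
The operator $d/d\tau-A$ has a bounded inverse, because $A$ has no imaginary eigenvalue. For small $\eta_2$ and $\eta$ we conclude that $D_0\lesssim\frac12D_0$. Evaluating near $t=t_1$ shows that $v-F$ and $\lambda-\lambda_*$ decay like $e^{-\kappa t}$, which gives \eqref{tends}. Finally $\omega\ge\rho\eps/2$, so $t_+$ is bounded uniformly in $K$.
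\end{proof}

\section{Construction of the sheets}

We need two kinds of models. In the first a dominant cosine is replaced by another one, of slightly higher frequency. This is done with the help of a third, small cosine, which grows in the process. Models of the second kind bring the small cosine back to its original size.

For the first kind we use three nearly parallel frequencies. Let $\mathcal O$ be the set of $a\in\R^3$ such that either all $a_j$ are positive, or one of them exceeds the sum of the absolute values of the others. If the $a_j$ are the sides of a triangle, let $S$ be its area and $\pi\omega_j$ the angle opposite to $a_j$. Otherwise let $S=0$, let $\omega_j=1$ for the largest $a_j$ and $\omega_j=0$ for the others. The following lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{paraxial}
Let $\vartheta\in\R^3$, $d_{ij}=(\vartheta_i-\vartheta_j)^2$ and $G_{ij}=\cos\beta(\vartheta_i-\vartheta_j)$. As $\beta\to0$ we have $\beta^{-2}V_j\to a_jP_j$ locally uniformly in $\mathcal O$, where
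\begin{equation}\label{P}
P_j=\frac12\sum_ld_{jl}\omega_l+\frac{\omega_j}{4a_j^2}\sum_ld_{jl}a_l^2-\frac{S}{2\pi a_j^2}(d_{12}+d_{13}+d_{23}).
\end{equation}
The convergence is locally in $C^1$ where one $a_j$ exceeds the sum of the absolute values of the others.
\end{lemma}

\begin{lemma}\label{crossing}
There is $r\in(0,2/9]$ such that the following holds for every large $L$. Let $\vartheta=(0,1,-L)$. Then the system
\[
\dot a_1=a_1P_1,\qquad\dot a_2=a_2P_2,\qquad\dot a_3=a_3\big(P_3-L^2/2+r\big)
\]
induces a model on $\mathcal O\cap\{a_1+a_2+a_3=1\}$, whose zeros $b_-$ and $b_+$ are proportional to
\[
\Big(1,\,0,\,\frac{2\sqrt r}L\Big)\qquad\text{and}\qquad\Big(0,\,1,\,\frac{2\sqrt{L+1/2+r}}{L+1}\Big).
\]
\end{lemma}

\begin{proof}
We begin with the region where $a_1\approx a_2$. Set $\xi=L(a_2/a_1-1)$ and $q=La_3/a_1$, and let a prime denote the derivative with respect to $L\tau/\pi$. Let $\phi=\arcsin(\xi/q)$ if $|\xi|\le q$, let $\phi=\pm\pi/2$ if $\pm\xi>q$, and let $c=\cos\phi$. As $L\to\infty$ the system converges, locally uniformly in $\{q>0\}$, to
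\begin{equation}\label{inner}
\begin{split}
\xi'&=\tfrac12\phi\,(q^2-1)+q(1+\xi)c,\\
q'&=q\big(\tfrac\pi2+\phi\big)-\tfrac14c\,(1-2\xi+q^2)-\tfrac16q^2c^3 .
\end{split}
\end{equation}
To see this let $a_1=1$ and $\alpha=\pi\omega_3$. Then $\pi\omega_1\to\frac\pi2-\phi$, $\pi\omega_2\to\frac\pi2+\phi$, $L\alpha\to qc$ and $2S=a_2\sin\alpha$. The three terms of \eqref{P} contribute to $\pi(P_2-P_1)$ the limits $qc-\phi$, $\frac12\phi(1+q^2)$ and $q\xi c$. In $P_1$ the terms of order $L$ cancel. The first term of $\pi P_3/L$, after subtracting $\pi L/2$, tends to $\frac\pi2+\phi-\frac12qc$. The other two add up to
\[
\frac{\alpha}{4La_3^2}\Big((a_2-1)(d_{23}a_2-d_{13})-a_2+\frac{L^2\alpha^2}3+o(1)\Big)\to\frac c{4q}\Big(\xi^2+2\xi-1+\frac{q^2c^2}3\Big).
\]
Since $\xi^2=q^2(1-c^2)$ when $c\ne0$, we get \eqref{inner}.

Follow a solution of \eqref{inner} backwards from $(\xi,q)=(0,1/2)$. If $-q\le\xi\le0$ and $q<1$, then $\frac\pi2+\phi=\arcsin c\ge c+c^3/6$, and hence
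\[
\xi'\ge\tfrac12|\phi|(1-q^2)+q(1-q)c>0,\qquad q'\ge-\tfrac14c(1-q)^2 .
\]
In particular $(q+\xi/4)'\ge0$ when $q\ge1/2$. Therefore the backward solution satisfies $q+\xi/4\le1/2$, and so $q\le2/3$, as long as $|\xi|\le q$. As $|\xi|$ increases, it reaches the line $\xi=-q$ in finite time, at some $q=q_*\in(0,2/3]$. Beyond this line $q'=0$ and $\xi'>0$, so the solution passes through $(-1,q_*)$. It is the only solution from that point up to $\xi=0$. Indeed, the field is Lipschitz off the lines $|\xi|=q$. Near the crossing we may use $\xi/q$ as the independent variable, and the field is Lipschitz in $q$ for fixed $\xi/q$.

Now follow any solution forwards from $(0,1/2)$. It stays in $\{\xi>0\}$ since $\xi'>0$ on $\xi=0$. There we have $\frac\pi2q-\frac14-\frac5{12}q^2\le q'\le4q$. So the solution is global, and eventually $q\ge3$, because the lower bound is positive on $[1/2,3]$. Then $\xi'\ge4\phi+3c\ge3$, and eventually $\xi\ge20$. From then on, whenever $\xi\le q$,
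\[
\big(\log(\xi/q)\big)'\ge\tfrac49q-4>4 .
\]
Hence eventually $\xi>q$, where $q'=\pi q$. Thus the solution enters the open set $\{\xi>q>6\}$.

We return to finite $L$ and choose $r=q_*^2/2$. Where $a_1$ dominates, $y=a_2/a_1$ and $q$ satisfy
\begin{equation}\label{left}
\dot y=y\big(\tfrac12-\tfrac14(y^2+q^2)\big),\qquad\dot q=q\big(r-\tfrac14(y^2+q^2)\big).
\end{equation}
The point $(0,2\sqrt r)$ is a saddle, and its unstable curve lies on the invariant ellipse $y^2/2+q^2/(4r)=1$. On this curve $q<1$, so $a_1$ dominates until $\xi=-1$, and at that moment $q=q_*+o(1)$. By the Arzel\`a--Ascoli theorem, for large $L$ every continuation enters a fixed compact subset of $\{\xi>q>6\}$.

There $a_2$ dominates, and $y_j=a_j/a_2$ satisfy
\[
\dot y_1=y_1(\tfrac12-Z),\qquad\dot y_3=y_3(L+\tfrac12+r-Z),\qquad Z=\tfrac14(y_1^2+\bar q^2),\quad\bar q=(L+1)y_3 .
\]
The solution has entered the set $\{y_1>0,\ y_1+y_3<1,\ \bar q>5\}$. This set is forward invariant: $Z\le13/2$ when $\bar q=5$, and $\dot y_1+\dot y_3\le\frac12-\frac14\bar q^2+\bar q<0$ when $y_1+y_3=1$. In it $y_1$ decays exponentially, and then $Z\to L+\frac12+r$. At the limit point both eigenvalues are negative.
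\end{proof}

The models of the second kind are Lotka--Volterra systems for $b_1^2$ and $b_2^2$.

\begin{lemma}\label{volterra}
Let $d_j,\Gamma_j,X\ge0$ and
\begin{equation}\label{ratio}
R>\max\Big\{\frac{1+d_2X}{1+d_2\Gamma_2},\ \frac{1+d_1\Gamma_1}{1+d_1X}\Big\}.
\end{equation}
Then the following system is a model with $b_-=(1,0)$ and $b_+=(0,\sqrt R)$:
\begin{equation}\label{LV}
\begin{split}
\dot b_1&=b_1\big((1+d_1\Gamma_1)(1-b_1^2)-(1+d_1X)b_2^2\big),\\
\dot b_2&=b_2\big((1+d_2\Gamma_2)(R-b_2^2)-(1+d_2X)b_1^2\big).
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{ratio} the point $b_-$ is a saddle, whose unstable curve enters the positive quadrant, and $b_+$ is a sink. In this quadrant solutions are bounded and stay away from the origin. By \eqref{ratio} the derivative of
\[
\frac{\log b_2}{R(1+d_2\Gamma_2)}-\frac{\log b_1}{1+d_1\Gamma_1}
\]
is at least $c|b|^2$. Hence $b_1\to0$ and $b_2^2\to R$.
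\end{proof}

We can now close the cycle.

\begin{proposition}\label{cycle}
For every $\sigma>0$ there are $\delta_*>0$ and frames $\F_0,\dots,\F_m$, each of which satisfies the assumptions of Proposition \ref{link} for some model, with the following properties. Put $\F_{m+1}=\F_1$.
\begin{itemize}
\item[(i)] The initial wave of $\F_0$ is the plane wave.
\item[(ii)] For $i\ne1$ the final wave of $\F_i$ is the initial wave of $\F_{i+1}$.
\item[(iii)] The final wave of $\F_1$ is the initial wave of $\F_2$ with all frequencies multiplied by $\sqrt{1+\eps\delta_*}$.
\end{itemize}
Each function $f\in\E$ which generates one of these waves has its frequencies in a plane. It is a multiple of one cosine plus at most two further cosines, whose coefficients can be made smaller than any given number.
\end{proposition}

\begin{proof}
We choose first $L$ large and then $\beta$ small. Let $\F_1$ be a standard frame with
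\[
G_\eps=G_0+\eps\operatorname{diag}\big(0,\ \delta_*,\ \beta^2(L^2/2-r)\big),\qquad\delta_*=\beta^3 .
\]
Here $G_0$ is so close to the matrix of Lemma \ref{paraxial}, for $\vartheta=(0,1,-L)$, that the entries and the $V_j$ change by $o(\beta^2)$. For small $\beta$ Proposition \ref{link} applies with $\rho=\beta^2$ and the model of Lemma \ref{crossing}. The frame $\F_0$ is obtained from $\F_1$ by omitting $\theta_2$. Its model is \eqref{left} with $y=0$, which leads from $q=0$ to $q=2\sqrt r$.

In the remaining frames $f=\cos\theta_0+a_1\vphi_1+a_2\vphi_2$, the functional $\ell$ is the coefficient of $\cos\theta_0$, and $\theta_0$ has frequency exactly one. Each $\vphi_j$ has one of four types.
\[
\begin{array}{c|c|c|c}
\text{type}&\vphi_j&d_j&\Gamma_j\\ \hline
\mathrm{I}&\cos\theta_j,\ \ G_{0j}\text{ close to }1&1-G_{0j}^2&3/2\\
\mathrm{II}&\cos\theta_j,\ \ G_{0j}=0&1&3/2\\
\mathrm{III}&\sqrt2\cos(\gamma_j\theta_0)\cos\theta_j,\ \ \gamma_j=1/3&8/9&9/4\\
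\mathrm{IV}&\sqrt2\cos(\gamma_j\theta_0)\cos\theta_j,\ \ \gamma_j=14/15&29/225&9/4
\end{array}
\]
The types I and II are combined in a standard frame with $G_{12}=0$. In this case we put $X=1$.

Two of the types II, III, IV are combined on $(\R/30\pi\Z)\times(\R/2\pi\Z)^2$. We take $G_{01}=G_{02}=0$, $G_{jj}=d_j+\eps\delta_j$ and an irrational $G_{12}$, and we put $X=1+2G_{12}^2/(d_1d_2)$. The possible values of $X$ are dense in $(1,3)$. We require evenness in $\theta_0$ separately. The translation has first component $15\pi$, and the others are $0$ or $\pi$, chosen so that $\vphi_1,\vphi_2$ change sign. If a frequency $(m_0/15,m_1,m_2)$ has length one, then $m_1m_2=0$ by irrationality, and $|m_j|\le1$ for $j=1,2$ because $225-4\cdot29$ is not a square. Thus $\cos\theta_0,\vphi_1,\vphi_2$ span $\E$.

We claim that in all these frames, with $y_j=d_ja_j^2/4$, the reduced system is
\begin{equation}\label{LVfull}
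\dot a_j=a_j\big((1+d_j\Gamma_j)(E_j-y_j)-(1+d_jX)y_{3-j}+O(|a|^2(y_1+y_2))\big),\qquad E_j=\frac{d_j/2-\delta_j}{1+d_j\Gamma_j}.
\end{equation}
For the types I and II this is Lemma \ref{taylor}(a). The remainder is uniform as the number $d_1$ of type I tends to zero. Indeed, it is a smooth function of $(a_1^2,a_2^2,d_1)$ which vanishes for $d_1=a_2=0$. So it is a combination of $d_1a_1^4$, $a_1^2a_2^2$ and $a_2^4$ with smooth coefficients.

For the types III and IV write $\sqrt2\vphi_j=\cos(\gamma_j\theta_0+\theta_j)+\cos(\gamma_j\theta_0-\theta_j)$. The Taylor coefficients in question are means of products of a $2\pi$-periodic function of $\theta_0$ with at most four exponentials of the other phases. None of $2\gamma_j$, $4\gamma_j$, $2\gamma_1\pm2\gamma_2$ is an integer, so the means are the same as for independent phases. Lemma \ref{taylor}(a) therefore applies again, and it gives $\Gamma_j=\frac12(\frac32+3)$. This proves \eqref{LVfull}.

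We call $E_j$ the \emph{level} of $\vphi_j$. It can be prescribed by the choice of $\delta_j$. Let $b_j=a_j\sqrt{d_j/(4E_1)}$, $\rho=E_1$ and $R=E_2/E_1$. Then $\rho^{-1}W$ differs from \eqref{LV} by $O(E_1/d_1+E_1/d_2)$, locally in $C^1$, and $\ell(B)=O(E_1)$. We use the following five models, with $d_j=0$ for type I.
\[
\begin{array}{c|ccccc}
&\mathrm{I\to II}&\mathrm{II\to III}&\mathrm{III\to IV}&\mathrm{IV\to II}&\mathrm{II\to I}\\ \hline
X&1&1.85&9/4&3/2&1\\
\text{right side of \eqref{ratio}}&1&<0.882&1&<1.082&5/4\\
R&2&0.9&1.01&1.09&2
\end{array}
\]
The decisive fact is that
\[
0.9\cdot1.01\cdot1.09<1 .
\]
Thus the loop $\mathrm{II\to III\to IV\to II}$ lowers the level. Assumption (a) of Proposition \ref{link} allows us to vary $X$ and $R$ in small fixed intervals. Hence, by repeating the loop, we can multiply the level by any sufficiently small prescribed factor.

The initial wave of $\F_1$ depends on $(\theta_1,\theta_3)$. It is of type I, with $d\sim\beta^2L^2$ and level $E_-\sim\beta^2r$ as $\beta\to0$. The final wave depends on $(\theta_2,\theta_3)$. After division of its block of $G_\eps$ by $1+\eps\delta_*$ it is of type I, with $d\sim\beta^2(L+1)^2$ and level $E_+\sim\beta^2(L+\frac12+r)$. Let $\F_2$ be the frame $\mathrm{I\to II}$ which contains this block, and let $\F_m$ be the frame $\mathrm{II\to I}$ which contains the block of $(\theta_1,\theta_3)$. Between them we insert loops which lower the level from $2E_+$ to $E_-/2$. This is possible when $L$ is large.

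In these frames the distance to the models is $O(1/L)+o(1)$ as $\beta\to0$, apart from the variations of $X$ and $R$, and the levels are $O(\beta^2L)$. So (a) and (b) hold. Consecutive frames contain the same two-dimensional frame, and by \eqref{LVfull} its reduced field has only one small positive zero. Hence the waves agree. Their small coefficients are $O(L^{-1/2})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sheet}]
Take $\sigma$ from Proposition \ref{trapped} and the frames from Proposition \ref{cycle}. Then fix a small $\eps$ and take $K$ from Proposition \ref{trapped}. From now on the constants may depend on $\eps$.

Number the terms of the infinite sequence $\F_0,\F_1,\dots,\F_m,\F_1,\dots,\F_m,\dots$ by $i=1,2,\dots$. Let $n_1=1$. Let $n_{i+1}=n_i\sqrt{1+\eps\delta_*}$ if the $i$th term is $\F_1$, and $n_{i+1}=n_i$ otherwise. Thus $n_i$ grows geometrically. Put $T_i=T+i^2$. We apply Proposition \ref{link} in the $i$th frame with the parameter $K/n_i\le K$, restrict the solution to $|t|\le T_i$ and compose it with $x\mapsto n_ix$. The resulting \emph{piece} is $p$-harmonic in a slab of width $2T_i/n_i$ and depends on $z$ through the factor $e^{Kz}$. The zeroth piece is the solution of Proposition \ref{trapped} on $0\le t\le T$.

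By Proposition \ref{cycle} each piece ends near the wave near which the next one begins. We translate the $i$th piece in $t$ so that it overlaps the previous one in a slab of width $1/n_i$. We apply an orthogonal map of $x'$ and multiply by a constant so that the two waves coincide. In the overlap we interpolate with a cut-off function of $t$. Waves have no critical points, so by \eqref{tends} Lemma \ref{absorb} applies for large $T$. It gives a smooth metric, Euclidean outside the overlaps, with
\[
|D^k(g_T-I)|\le C_kn_i^{k+1}e^{-\kappa T_{i-1}}\qquad\text{in the $i$th overlap}.
\]
The right side is at most $C_k'e^{-\kappa T}$ and tends to zero as $i\to\infty$.

The pieces fill a slab $0\le t<t_\infty$, where $t_\infty\le T+\sum2T_i/n_i\le CT$. Let $A_i$ be the amplitude at the beginning of the $i$th piece. Since $\lambda\ge\sigma\sqrt\eps/2$ in Proposition \ref{link}, we have $A_{i+1}\le Ce^{-cT_i}A_i$, and $|u_T|+|Du_T|\le Cn_iA_ie^{Kz}$ on the $i$th piece. Hence $u_T$ and $Du_T$ tend to zero as $t\to t_\infty$. We set $u_T=0$ and $g_T=I$ for $t\ge t_\infty$ and extend both by reflection in $t=0$. The properties (i)--(iii) follow.
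\end{proof}

\section{The case of $p(x)$-harmonic functions}

In this section $\eps=p_0-2$. We first construct one sheet for the weighted equation
\begin{equation}\label{weighted}
\diver\big(e^{h}|Du|^{\eps}Du\big)=0,\qquad h=h(x',t).
\end{equation}
A solution of \eqref{weighted} solves \eqref{px} for $p=p_0+h/\log|Du|$. The logarithm is large when $u$ is small, so $h$ need not be small. On the other hand Lemma \ref{absorb} must be replaced by a result for scalar weights.

For this we use the coerciveness theorem of Aronszajn \cite{Ar}, see also \cite{Ag}. \emph{Let $L_1,\dots,L_m$ be second order operators with smooth coefficients on $\T\times[t_1,t_2]$. Assume that at no point their principal symbols have a common zero $(\xi,\tau)\ne0$ with $\xi$ real and $\tau$ complex. Then $\|\phi\|_{H^2}\le C(\sum\|L_j\phi\|_{L^2}+\|\phi\|_{L^2})$ for all $\phi\in H^2$.}

\begin{lemma}\label{glue}
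Let $U=e^{Kz-\lambda_*t}F$ be the wave generated by $f\in\E$ in some frame. Assume that the frequencies of $f$ lie in a plane, and that $f$ is a cosine plus at most two cosines whose coefficients are less than a small absolute constant. There is $K_0>0$ such that the following holds for $\eps,K\in[0,K_0]$.

Let $v_0\in\Sy$ be defined on $\T\times[0,1]$ with $\|v_0-e^{-\lambda_*t}F\|_{C^k}\le C_k\delta$ for all $k$, and let $e^{Kz}v_0$ be $p_0$-harmonic for $t\notin[1/3,2/3]$. If $\delta$ is small, there are smooth $w,h$ which vanish to infinite order at $t=0,1$ such that $e^{Kz}(v_0+w)$ solves \eqref{weighted}, and $\|w\|_{C^k}+\|h\|_{C^k}\le C_k'\sqrt\delta$ for all $k$.
\end{lemma}

\begin{proof}
Let $\mathcal D(v)=e^{-Kz}(\Delta+\eps\Delta_\infty)(e^{Kz}v)$. We have to solve $\mathcal D(v_0+w)+Dh\cdot D(v_0+w)=0$. The linearization is $P(w,h)=\mathcal D'(v_0)w+Dv_0\cdot Dh$, and we write its formal adjoint as $P^*\phi=(L\phi,-X\phi)$. As $\eps,K,\delta\to0$ the coefficients converge in $C^\infty$ to those of
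\[
L=\Delta,\qquad X=DU_0\cdot D,\qquad U_0=e^{-t}f .
\]

\emph{Step 1.} We claim that on $\Sigma_s=\T\times(s,1-s)$, uniformly for $0\le s\le1/4$,
\begin{equation}\label{coercive}
\|\phi\|_{L^2(\Sigma_s)}\le C\|P^*\phi\|_{H^3(\Sigma_s)}\qquad\text{for }\phi\in\Sy\cap H^5 .
\end{equation}
In the limit the operators $L$, $X^2$ and $[X,[X,L]]$ have, up to sign, the symbols
\[
\zeta\cdot\zeta,\qquad(DU_0\cdot\zeta)^2,\qquad4(D^2U_0\,\zeta)\cdot(D^2U_0\,\zeta)-2D^3U_0(DU_0,\zeta,\zeta),
\]
where $\zeta=(\xi,\tau)$. Let first $f=\cos x_1$. If the first two symbols vanish, then $\tau=\pm i|\xi|\ne0$, $\cos x_1=0$ and $\xi_1=0$. The third symbol is then $2e^{-2t}\tau^2\ne0$. The absence of common zeros is an open condition on the 3-jet of $f$, so it holds for our $f$. Aronszajn's theorem gives $\|\phi\|_{H^2}\le C(\|P^*\phi\|_{H^3}+\|\phi\|_{L^2})$, and this persists under small changes of the coefficients and of $s$. By compactness, \eqref{coercive} follows once we show that a harmonic function $\phi\in\Sy$ with $DU_0\cdot D\phi=0$ vanishes.

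Functions in $\Sy$ have mean zero, so $\phi=\sum_{\mu\ne0}e^{-\mu t}\psi^\mu$, where $\psi^\mu$ is an even trigonometric polynomial with frequencies of length $|\mu|$. Each Fourier coefficient of $DU_0\cdot D\phi$ involves finitely many $\mu$. Hence every $\psi=\psi^\mu$ satisfies $\mu\psi f+D'\psi\cdot D'f=0$. In terms of Fourier coefficients,
\begin{equation}\label{fourier}
\sum_{\xi+k=l}(\mu-\xi\cdot k)\psi_\xi f_k=0\qquad\text{for every }l .
\end{equation}
Let $\xi$ be a frequency of $\psi$. Some linear form attains its maximum over the frequencies of $\psi$ only at $\xi$, and over those of $f$ only at one point $k$. For $l=\xi+k$ the sum has one term, so $\xi=\mu k$. Both maxima are positive, and so $\mu>0$. Thus all frequencies of $\psi$ are $\mu$ times frequencies of $f$. If $\mu\ne1$, the triangle inequality shows that for $l=(\mu-1)k$ the sum consists of the single term $2\mu\psi_{\mu k}f_{-k}\ne0$. Hence $\mu=1$.

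The frequencies of $f$ lie on a circle, so \eqref{fourier} now gives $\psi_kf_{k'}+\psi_{k'}f_k=0$ for $k'\ne\pm k$. Therefore $|\psi_k|=a|f_k|$ for some $a\ge0$ and all $k$. At the origin $D'f=0$ and $f\ne0$, so $\psi(0)=0$. Since one cosine dominates, this forces $a=0$.

\emph{Step 2.} Let $d=t(1-t)$ and $\varrho=e^{-1/d}$. Integrating the square of \eqref{coercive} against $\varrho'(s)\,ds$ gives
\[
\int\varrho\,\phi^2\le C\sum_{j=0}^3\int\varrho\,|D^jP^*\phi|^2 .
\]
The right side is therefore the square of a Hilbert norm on those $\phi\in\Sy\cap H^5_{loc}$ for which it is finite. Let $R\in\Sy$ with $\varrho^{-1/2}R\in L^2$, and let $\phi$ represent the functional $\psi\mapsto\int R\psi$. Then
\[
(w,h)=\sum_{j=0}^3(D^j)^*\big(\varrho\,D^jP^*\phi\big)\qquad\text{satisfies}\qquad P(w,h)=R .
\]
This is an elliptic equation of order ten for $\phi$. After division by $\varrho$ and rescaling of a ball $B$ of radius $d^2/8$ to unit size, its coefficients are bounded in every $C^k$. Interior Schauder estimates yield
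\begin{equation}\label{schauder}
\|w\|_{C^{k+2,1/2}(B)}+\|h\|_{C^{k+3,1/2}(B)}\le C_kd^{-C_k}\big(\varrho^{1/2}\|\varrho^{-1/2}R\|_{L^2}+\|R\|_{C^{k,1/2}(2B)}\big).
\end{equation}

\emph{Step 3.} With $(w,h)$ given by Step 2, our equation reads $R=-\mathcal D(v_0)+\mathcal Q(w,h)$, where $\mathcal Q$ is at least quadratic. We measure $R$ by $\sup_B\varrho^{-3/5}\|R\|_{C^{0,1/2}(B)}$. Then $\mathcal D(v_0)$ has norm $O(\delta)$. By \eqref{schauder} the term $\mathcal Q$ carries the factor $d^{-C}\varrho\le C\varrho^{3/5}$. The contraction principle gives a solution with $|w|+|h|\le C\delta\varrho^{2/5}$.

Suppose that the local $C^{k,1/2}$ norms of $R$ are bounded by a power of $1/d$. By \eqref{schauder} the same is true for $h$ in $C^{k+3,1/2}$. By the nondegenerate equation \eqref{weighted} it is true for $w$ in $C^{k+4,1/2}$, and so for $R=P(w,h)$ in $C^{k+2,1/2}$. Thus $|D^kw|+|D^kh|\le C_kd^{-C_k}$ for all $k$. Interpolation gives $|D^kw|+|D^kh|\le C_k'\sqrt\delta\,\varrho^{1/6}$.
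\end{proof}

Since Lemma \ref{glue} requires a small $K$, we also replace Proposition \ref{trapped}.

\begin{lemma}\label{well}
Let $0<K_0<1$. There is a smooth $h_0(x_1,t)$, periodic in $x_1$, even in $t$ and supported in $\{|t|<1\}$, with the following property. For small $\eps$ the equation \eqref{weighted} with $h=h_0$ has a smooth solution $e^{Kz}v(x_1,t)$ with $0<K<K_0$. It is periodic in $x_1$, even in $t$, has no critical points and tends to the plane wave as $t\to\infty$.
\end{lemma}

\begin{proof}
We work with functions $v$ which are even in $x_1$ and in $t$ and satisfy $v(x_1+\pi,t)=-v(x_1,t)$. Let $h_0$ be even in both variables, $\pi$-periodic in $x_1$, very large near the origin, and supported in the discs of radius $1/2$ around the points $(\pi j,0)$. For $\eps=0$ the equation is
\[
\mathcal Lv:=\Delta v+Dh_0\cdot Dv+K^2v=0,
\]
with zero boundary values on the strip $|x_1|<\pi/2$. A test function which equals one on the central disc shows that the bottom $K^2>0$ of the spectrum is less than $K_0^2$. It lies below the essential spectrum $[1,\infty)$, so it is a simple eigenvalue with a positive eigenfunction $v$. By Hopf's lemma $e^{Kz}v$ has no critical points. By separation of variables we may normalize $v=e^{-\lambda_*|t|}(\cos x_1+O(e^{-2|t|}))$.

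For $\eps>0$ write $v=e^{-\lambda_*[t]}(F+w)$. Here $F,\Lambda$ belong to the plane wave, $\lambda_*^2=\Lambda^2-K^2$, the function $[t]$ is smooth, even and equal to $|t|$ for $|t|\ge1$, and $w\in e^{-|t|}C^{2,1/2}$. We solve for $(w,K)$ by the implicit function theorem. The linearized equation at $\eps=0$ is
\[
\mathcal L\big(e^{-\lambda_*[t]}\dot w-\dot\lambda_*[t]v\big)+2K\dot Kv=R\in e^{-(\lambda_*+1)|t|}C^{0,1/2}.
\]
The Fredholm alternative determines $\dot K$, and then $e^{-\lambda_*[t]}\dot w$ up to a multiple of $v$. Separation of variables for $|t|>1$ gives $\dot w=a\cos x_1+O(e^{-|t|})$, and exactly one choice of the multiple makes $a=0$. So the linearization is invertible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainpx}]
Fix the frames of Proposition \ref{cycle}, then a number $K_0$ for which Lemma \ref{glue} applies to all their waves, then $h_0$, and finally $\eps$. We repeat the proof of Theorem \ref{sheet} with one large $T$, taking the zeroth piece from Lemma \ref{well}. In each overlap we use Lemma \ref{glue} twice: first to pass from the old piece to the common wave, and then to pass from the wave to the new piece. We obtain a solution $u_*\in C^1$ of \eqref{weighted} with $|u_*|+|Du_*|\le Ce^{Kz}$, such that $u_*$ and $h$ vanish for $|t|\ge C$. After a translation in $t$ we have $h=0$ and $|Du_*|\ge ce^{Kz}$ for $|t|\le1$. In the $i$th overlap
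\begin{equation}\label{flat}
|D^kh|\le C_kn_i^ke^{-\kappa T_{i-1}/2}\quad(k\ge0),\qquad\big|D^k\log|Du_*|\big|\le C_kn_i^k\quad(k\ge1).
\end{equation}
On the support of $h_0$ these derivatives are bounded, and elsewhere $h=0$.

Define $u$ by \eqref{stack} with every $u_j$ replaced by $u_*$. In the $j$th sheet set
\[
p(x)=p_0+\frac{h(N_j(x-t_je_n))}{\log|Du(x)|}
\]
where the numerator is nonzero, and set $p=p_0$ everywhere else. For large $j_0$ and $|z|\le2$ we have $\log|Du|\le-\Theta_j$ in the $j$th sheet. By \eqref{flat} the quotient is smooth up to and across the boundary of the sheet, and its $C^k$ norm is at most $C_kN_j^k/\Theta_j$. This tends to zero as $j\to\infty$. Hence $p$ is smooth for $|z|\le2$, and it is as close to $p_0$ in $C^k$ as we wish if $j_0$ is large. We extend it to $\R^n$ by cutting off $p-p_0$ in $1<|z|<2$.

In the $j$th sheet $|Du|^{p(x)-2}Du=e^{h(N_j(x-t_je_n))}|Du|^{p_0-2}Du$, so $u$ solves \eqref{px} in $\Omega$. The assumptions of Proposition \ref{shield} hold with the constant $p_0$, and we conclude as in the proof of Theorem \ref{main}.
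\end{proof}

\appendix

\section{Proofs of Lemmas \ref{taylor} and \ref{paraxial}}\label{app}

We write $c_j=\cos\theta_j$, $s_j=\sin\theta_j$ and $Q=Q_f$.

\begin{proof}[Proof of Lemma \ref{taylor}]
Let $Z_{ij}=c_ic_j+G_{ij}s_is_j$ and $Z_{ij}'=c_ic_j-G_{ij}s_is_j$. With $a_0=1$, integration by parts gives
\begin{equation}\label{logQ}
Q=\sum_{i,j}a_ia_jZ_{ij},\qquad V_j=\av{(fc_j-D'f\cdot D'c_j)\log Q}=\sum_ia_i\av{Z_{ij}'\log Q}.
\end{equation}

(a) The coefficient $V_j$ is odd in $a_j$ and even in the other $a_l$, so we may consider the terms one at a time. Let first $f=c_0+ac_1$, and drop the indices of $Z_{01},Z'_{01},d_1$. Then
\[
\log Q=a^2+2(a-a^3)Z-2a^2Z^2+\tfrac83a^3Z^3+O(a^4).
\]
We have $\av{ZZ'}=d/4$, $\av{Z^2\cos2\theta_j}=d/8$ and $\av{Z^3Z'}=\frac9{64}d(2-d)$. Hence $V_0=\frac14da^2+O(a^4)$ and
\[
V_1=\tfrac12d(a-a^3)-\tfrac14da^3+\tfrac38d(2-d)a^3+O(a^5)=\tfrac12da-\tfrac38d^2a^3+O(a^5).
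\]
Next, differentiating \eqref{logQ} at $a_j=0$ gives
\begin{equation}\label{rare}
\partial_{a_j}V_j=\Big\langle\frac{f^2-(k_j\cdot D'f)^2}Q\Big\rangle .
\end{equation}
Let $f=c_0+ac_l$, so that $1/Q=1-2aZ_{0l}+a^2(4Z_{0l}^2-1)+O(a^3)$. The coefficient of $a^2$ in $\av{f^2/Q}$ is $-d_l/4$. In $\av{(G_{0j}s_0+aG_{jl}s_l)^2/Q}$ it is
\[
\tfrac12G_{jl}^2-G_{0j}G_{0l}G_{jl}+\tfrac14G_{0j}^2(3G_{0l}^2-1)=\tfrac12(G_{jl}-G_{0j}G_{0l})^2-\tfrac14G_{0j}^2d_l .
\]
This gives the mixed terms. Finally let $G_{01}=1$, $G_{02}=G_{12}=0$ and $a_2=0$. Then $Q$ depends only on $\theta_0-\theta_1$, so $D'Q=0$ and $V_0=V_1=0$. The mean in \eqref{rare} for $j=2$ is $\av{f^2/Q}=1/2$.

(b) The term of second order in $V_0$ involves only two of the phases $\theta_1,\theta_2,\theta_3$, and so does the linear term in $V_1$. They are given by (a) with $d_j=8/9$. By \eqref{logQ} the coefficient of $b^2$ in $V_1$ is
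\[
2\av{Z_{03}Z_{12}'}+2\av{Z_{02}Z_{13}'}+2\av{Z_{23}Z_{01}'}-4\av{Z_{02}Z_{03}Z_{01}'} .
\]
Here $3Z_{ij}=\cos(\theta_i-\theta_j)+2\cos(\theta_i+\theta_j)$ and $3Z_{ij}'=2\cos(\theta_i-\theta_j)+\cos(\theta_i+\theta_j)$. Using $\sum\theta_j=0$ we find that each of the first three means is $1/9$, and the last one is $\frac14(8+2+2)/27=1/9$. The sum is $2/9$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{paraxial}]
Take $k_j=(\cos\beta\vartheta_j,\sin\beta\vartheta_j)$ and write $D'f=(f_1,f_2)$. Then $V_j=2\av{c_jN/Q}$, where
\[
N=\tfrac12D'f\cdot D'Q=\sum_ja_jc_j(k_j\wedge D'f)^2=\sum_ja_jc_j\Big(\sum_la_ls_l\sin\beta(\vartheta_l-\vartheta_j)\Big)^2 .
\]
Let $z_j=a_je^{i\theta_j}$, $\psi=\sum z_j$, $\psi_1=\sum\vartheta_jz_j$ and $\psi_2=\sum\vartheta_j^2z_j$. As $\beta\to0$ we have $Q\to|\psi|^2$ and
\[
\beta^{-2}N\to N_0=\re\psi\,(\im\psi_1)^2-2\im\psi\,\re\psi_1\im\psi_1+\re\psi_2\,(\im\psi)^2 .
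\]
If one $a_j$ dominates, then $\psi\ne0$ and $\beta^{-2}V_j$ converges with all derivatives.

If all $a_j$ are positive we need uniform integrability. Since $|f_2|\le C\beta$, we have $N=ff_2^2+O(\beta^2|D'f|)$, and so $\beta^{-2}|N|/Q\le C(f^2+f_1^2)^{-1/2}$. The vector $(f,f_1)$ is a sum of three independent random vectors on nearly circular ellipses. The Fourier transform of its law is a product of three Bessel functions $J_0$, so it is $O(|\xi|^{-3/2})$. By the Hausdorff--Young inequality the density is bounded in $L^3$. By H\"older's inequality $(f^2+f_1^2)^{-1/2}$ is bounded in $L^{5/4}$. Thus $\beta^{-2}V_j\to2\av{c_jN_0/|\psi|^2}$ locally uniformly.

We compute the limit for $j=1$. It depends only on the differences of the $\vartheta_j$, so let $\vartheta_1=0$. Average first over a common shift of all the $\theta_j$. The part of degree one in $\re A\im B\im C$ is $\frac14\re(-\bar ABC+A\bar BC+AB\bar C)$. Hence the limit equals
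\begin{equation}\label{limit}
\re\Big\langle\frac{-\frac34\psi_1^2+\frac12|\psi_1|^2-\frac14\psi_2\bar\psi}{\psi}+\frac{\psi_2}2\Big\rangle,
\end{equation}
where now $\theta_1=0$ and the mean is over $\theta_2,\theta_3$. The last term has mean zero.

The mean of $z_3/\psi$ over $\theta_3$ is one if $|a_1+z_2|<a_3$, that is, if $|\theta_2-\pi|<\pi\omega_3$, and it is zero otherwise. Therefore, with $h=2S/(\pi a_1)$,
\[
\av{z_j/\psi}=\omega_j,\qquad\av{z_2z_3/\psi}=\av{\bar z_2z_3/\psi}=\av{z_2\bar z_3/\psi}=-h .
\]
From $\av{z_l}=0$ we also get $\av{z_l^2/\psi}=h-a_1\omega_l$ for $l=2,3$. Let $\Sigma=a_1\sum d_{1l}\omega_l$ and $\Sigma'=\frac{\omega_1}{a_1}\sum d_{1l}a_l^2$. Since $2\vartheta_2\vartheta_3=d_{12}+d_{13}-d_{23}$, we obtain
\[
\begin{gathered}
\av{\psi_1^2/\psi}=d_{23}h-\Sigma,\qquad\av{|\psi_1|^2/\psi}=\Sigma'-(d_{12}+d_{13}-d_{23})h,\\
\av{\psi_2\bar\psi/\psi}=\Sigma+\Sigma'-(d_{12}+d_{13})h .
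\end{gathered}
\]
Thus \eqref{limit} equals $\frac12\Sigma+\frac14\Sigma'-\frac14h(d_{12}+d_{13}+d_{23})=a_1P_1$.
\end{proof}

\begin{thebibliography}{HKM}

\bibitem[Ag]{Ag} S. Agmon, \emph{The coerciveness problem for integro-differential forms}, J. Analyse Math. 6 (1958), 183--223.

\bibitem[Al]{Al} G. Alessandrini, \emph{A small collection of open problems}, Rend. Istit. Mat. Univ. Trieste 52 (2020), 591--600.

\bibitem[Ar]{Ar} N. Aronszajn, \emph{On coercive integro-differential quadratic forms}, Conference on Partial Differential Equations, University of Kansas, 1954, Technical Report 14, 94--106.

\bibitem[ACP]{ACP} \'A. Arroyo, J. Calder and M. Parviainen, \emph{A counterexample to the pointwise validity of an asymptotic mean value property for $p$-harmonic functions}, arXiv:2609.28069.

\bibitem[Co]{Co} J. Corvino, \emph{Scalar curvature deformation and a gluing construction for the Einstein constraint equations}, Comm. Math. Phys. 214 (2000), 137--189.

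\bibitem[Da]{Da} L. Damascelli, \emph{Comparison theorems for some quasilinear degenerate elliptic operators and applications to symmetry and monotonicity results}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 15 (1998), 493--516.

\bibitem[DS]{DS} L. Damascelli and B. Sciunzi, \emph{Harnack inequalities, maximum and comparison principles, and regularity of positive solutions of $m$-Laplace equations}, Calc. Var. Partial Differential Equations 25 (2006), 139--159.

\bibitem[FZZ]{FZZ} X. Fan, Y. Zhao and Q. Zhang, \emph{A strong maximum principle for $p(x)$-Laplace equations}, Chinese J. Contemp. Math. 24 (2003), 277--282.

\bibitem[GK]{GK} C.-Y. Guo and M. Kar, \emph{Quantitative uniqueness estimates for $p$-Laplace type equations in the plane}, arXiv:1512.00673.

\bibitem[HKM]{HKM} J. Heinonen, T. Kilpel\"ainen and O. Martio, \emph{Nonlinear potential theory of degenerate elliptic equations}, Oxford University Press, 1993.

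\bibitem[Ju]{Ju} V. Julin, \emph{Generalized Harnack inequality for nonhomogeneous elliptic equations}, Arch. Ration. Mech. Anal. 216 (2015), 673--702.

\bibitem[Ki]{Ki} K. Kirchg\"assner, \emph{Wave-solutions of reversible systems and applications}, J. Differential Equations 45 (1982), 113--127.

\bibitem[Le]{Le} P. Le, \emph{An improved strong comparison principle for singular $p$-Laplace equations, with applications}, arXiv:2609.07877.

\bibitem[Li]{Li} P. Lindqvist, \emph{Notes on the stationary $p$-Laplace equation}, Springer, 2019.

\bibitem[Man]{Man} J. J. Manfredi, \emph{$p$-harmonic functions in the plane}, Proc. Amer. Math. Soc. 103 (1988), 473--479.

\bibitem[Mar]{Mar} O. Martio, \emph{Counterexamples for unique continuation}, Manuscripta Math. 60 (1988), 21--47.

\bibitem[Me]{Me} C. Mercuri, \emph{Unique continuation, nonexistence and bubbling for the critical $p$-Laplace equation II: the degenerate elliptic case and higher dimensions}, arXiv:2611.06694.

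\bibitem[Mi]{Mi} K. Miller, \emph{Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with H\"older continuous coefficients}, Arch. Rational Mech. Anal. 54 (1974), 105--117.

\bibitem[Pl]{Pl} A. Pli\'s, \emph{On non-uniqueness in Cauchy problem for an elliptic second order differential equation}, Bull. Acad. Polon. Sci. S\'er. Sci. Math. Astronom. Phys. 11 (1963), 95--100.

\bibitem[To]{To} P. Tolksdorf, \emph{On the Dirichlet problem for quasilinear equations in domains with conical boundary points}, Comm. Partial Differential Equations 8 (1983), 773--817.

\bibitem[Tr]{Tr} N. S. Trudinger, \emph{On Harnack type inequalities and their application to quasilinear elliptic equations}, Comm. Pure Appl. Math. 20 (1967), 721--747.

\bibitem[Wo]{Wo} T. H. Wolff, \emph{Gap series constructions for the $p$-Laplacian}, J. Anal. Math. 102 (2007), 371--394.

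\end{thebibliography}

\end{document}
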